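# The commuting scheme: Koszul homology and the failure of rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scheme $C(\mathfrak g)=\{(x,y):[x,y]=0\}$ is the local model for flat connections on a two-torus. We determine the homology of its Koszul complex for every complex reductive Lie algebra $\mathfrak g$. All the nonzero homology modules are maximal Cohen–Macaulay. We then show that $C(\mathfrak g)$ fails to have rational singularities for all but finitely many simple $\mathfrak g$, in contrast with surfaces of higher genus. For $n\ge 22$, the variety of pairs of commuting $n\times n$ matrices is not Du Bois, and it is not $F$-pure in any positive characteristic. Quot schemes of at least $72$ points on a smooth surface are not Du Bois in any rank at least two. This disproves conjectures of Kadyrsizova and of Stark.

## 1. Introduction

### 1.1. Background and previous results

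Huebschmann [Hu] showed that, near a central Yang–Mills connection $A$ on a closed surface, the moduli space is the reduction of a quadratic momentum map $\Theta_A$ on $H^1_A$. The resulting problem is to understand the singularities of $\Theta_A^{-1}(0)$. After complexification, these are the singularities of the representation scheme of the surface group, or equivalently of the moduli stack of flat connections.

For genus at least two and $G$ complex semisimple, the answer is known: $\mathrm{Hom}(\pi_1,G)$ is a complete intersection with rational singularities. This is due to Aizenbud–Avni [AA] in large genus, Budur [Bu] for $SL_n$, and Herbig–Schwarz–Seaton [HSS] in general.

In genus one, $H^1_A=z_A\oplus z_A$, where $z_A$ is the Lie algebra of the stabilizer, and $\Theta_A(x,y)=[x,y]$. The local model is therefore a commuting scheme $C=C(\mathfrak g)$. Its equations do not form a regular sequence. The best previous results are the following.

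* $C$ is irreducible of dimension $\dim\mathfrak g+\operatorname{rk}\mathfrak g$ [MT, Ri].
* Ginzburg [Gi] proved that its normalization is Cohen–Macaulay.
* Sempliner and Yang [SY] recently proved that $C$ itself is normal and Cohen–Macaulay, as conjectured by Artin and Hochster. Their proof uses the categorical local Langlands correspondence. Earlier preprints on this conjecture include [Ch, SXY].
* Li, Nadler and Yun [LNY] used Langlands duality to describe the $G$-invariant part of the derived coordinate ring of the group commuting scheme.

Two questions remained: what is the full derived structure of $C$, and are its singularities rational?

The expected answer to the second was yes. Kadyrsizova [Ka, Conjecture 2] conjectured that the variety of commuting matrices is $F$-regular. Stark [St, Conjecture 3.1] conjectured that Quot schemes of points on smooth surfaces have rational singularities; see also [Je, Problem II]. We answer both questions.

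### 1.2. Results

Let $G$ be a connected complex reductive group, with maximal torus $T$, Weyl group $W$ and rank $r$. Put $S=\mathbb C[\mathfrak g\times\mathfrak g]$. The coordinate ring of the derived commuting scheme is the Koszul complex
$$K=S\otimes\Lambda^\bullet\mathfrak g^*,\qquad \partial\xi=\xi([x,y])\quad(\xi\in\mathfrak g^*),$$
so that $C=\operatorname{Spec}H_0(K)$. Writing $gs$ for $\mathrm{Ad}_g s$, put
$$Y=G/T\times\mathfrak t\times\mathfrak t,\qquad q:Y\to C,\quad (gT,s,t)\mapsto(gs,gt).$$
The group $W$ acts on $Y$ by $w(gT,s,t)=(g\dot w^{-1}T,ws,wt)$. Let $R$ be the integral closure of $q^*S$ in $\mathbb C[Y]$. Then $X=\operatorname{Spec}R$ is the normalized *isospectral commuting variety* of [Gi].

Pullback by $q$, together with $\xi\mapsto(\xi\circ\mathrm{Ad}_g)|_{\mathfrak t}$, defines an algebra map
$$\Phi:H_\bullet(K)\longrightarrow(\mathbb C[Y]\otimes\Lambda^\bullet\mathfrak t^*)^W .$$

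**Theorem A.** *The map $\Phi$ gives an isomorphism of algebras*
$$H_\bullet(K)\;\cong\;(R\otimes\Lambda^\bullet\mathfrak t^*)^W .$$
*In particular, $H_i(K)$ is a maximal Cohen–Macaulay module of rank $\binom ri$ on $C$ for $0\le i\le r$. Thus the commutator ideal is strongly Cohen–Macaulay.*

The case $i=0$ gives a short independent proof that $C=X/W$ is normal and Cohen–Macaulay. The new content is the case $i>0$. Since $R^G=\mathbb C[\mathfrak t^2]$, taking invariants gives
$$H_\bullet(K)^G\cong(\mathbb C[\mathfrak t^2]\otimes\Lambda^\bullet\mathfrak t^*)^W.$$
This is the derived Harish-Chandra conjecture of [BFPRW], the Lie algebra counterpart of the formula in [LNY].

Rational singularities are Du Bois, so failing to be Du Bois is the stronger conclusion in the next theorem.

**Theorem B.** *Let $\mathfrak g$ be a complex reductive Lie algebra.*

1. *$C(\mathfrak g)$ does not have rational singularities if $\mathfrak g$ has a simple factor*
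$$\mathfrak{sl}_n\ (n\ge21),\quad \mathfrak{so}_{2r+1}\text{ or }\mathfrak{sp}_{2r}\ (r\ge10),\quad \mathfrak{so}_{2r}\ (r\ge11),\quad\text{or}\quad \mathfrak e_8 .$$
*If this factor is neither $\mathfrak{sl}_{21}$ nor $\mathfrak{so}_{22}$, then $C(\mathfrak g)$ is not Du Bois. The same statements hold for $\mathrm{Hom}(\mathbb Z^2,G)$ at the trivial representation.*
2. *If $\mathfrak g$ is simple and not of type $A_1,\dots,A_5$ or $B_2$, then $X$ does not have rational singularities.*

**Theorem C.** *Over every algebraically closed field of positive characteristic, and for every $n\ge22$, the reduced variety of pairs of commuting $n\times n$ matrices is not $F$-pure (that is, not Frobenius split). Its normalization is not $F$-injective.*

This disproves [Ka, Conjecture 2]. It also disproves [Ka, Conjecture 3], that the scheme of pairs with diagonal commutator is always $F$-pure. Indeed, the commuting variety is an irreducible component of that scheme, and components of Frobenius split schemes are Frobenius split [BK, §1.2].

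**Theorem D.** *Let $\mathcal F$ be a vector bundle of rank at least $2$ on a smooth quasi-projective complex surface. For $n\ge72$, the scheme $\mathrm{Quot}^n(\mathcal F)$ of length $n$ quotients is not Du Bois. In particular, it does not have rational singularities.*

This disproves Stark's conjecture in every rank at least two. In rank one the Quot scheme is the Hilbert scheme of points, which is smooth.

We do not claim that the numerical thresholds are optimal. The bad singularities are invisible on the quotient $C/\!/G=\mathfrak t^2/W$.

Theorem B contradicts the rationality assertions of the preprint [CZ]. That preprint also asserts that $C$ is Gorenstein. This already fails for $\mathfrak{sl}_2$, where $C$ is the variety of $2\times3$ matrices of rank at most one.

### 1.3. Method

For Theorem A we construct a transfer from commuting pairs in a Borel subalgebra to commuting pairs in $\mathfrak g$, in analogy with the Becker–Gottlieb transfer for $BT\to BG$. It splits $K$ off a complex whose homology follows from Ginzburg's work.

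For Theorems B–D we exhibit canonical forms that acquire poles on a resolution. For matrices, an alternating polynomial of degree $O(n^{3/2})$ competes with about $n^2/4$ directions of degeneration. The alternating polynomials are the determinants familiar from Haiman's work [Ha]. The comparison of growth rates is in the spirit of Iarrobino's proof that Hilbert schemes of points can be reducible.

## 2. The Borel complex

In Sections 2 and 3 we assume that $\mathfrak g$ is semisimple. This suffices for Theorem A, since a centre $\mathfrak z$ tensors both sides with $\mathbb C[\mathfrak z^2]\otimes\Lambda^\bullet\mathfrak z^*$. All gradings give degree $1$ to linear coordinates and degree $2$ to Koszul generators.

Fix a Borel subgroup $B\supset T$, with Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$. Put
$$M=\mathfrak g\times\mathfrak g,\qquad \widetilde M=G\times_B(\mathfrak b\times\mathfrak b),$$
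and let $\pi:\widetilde M\to M$ be the natural projective morphism. Let $\mathcal N\subset\mathcal E$ be the vector bundles on $\widetilde M$ with fibres $g\mathfrak n\subset g\mathfrak b$. Then $\mathcal E/\mathcal N=\mathfrak t\otimes\mathcal O$. The commutator is a section of $\mathcal N$, and hence also of $\mathcal E$. Denote the two Koszul complexes by
$$\mathcal A=\Lambda^\bullet\mathcal N^*,\qquad \widetilde K=\Lambda^\bullet\mathcal E^* .$$

We use the following result.

**Ginzburg's theorem** ([Gi, Theorem 1.3.4 and Corollary 4.5.3]; see also [BG, §§2.1–2.2]). *The variety $X$ is Cohen–Macaulay with trivial canonical sheaf. The complex $R\Gamma(\widetilde M,\mathcal A)$ has homology only in degree zero, and this homology is isomorphic to $R$ as a graded $S$-module.*

Put $P=R\pi_*\widetilde K$, regarded as a complex of $S$-modules. The inclusion $\mathcal E\subset\mathfrak g\otimes\mathcal O$ gives a restriction map
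$$\rho:K\to P.$$
The morphism $\iota:Y\to\widetilde M$, $(gT,s,t)\mapsto[g,s,t]$, together with the inclusions $\mathrm{Ad}_g:\mathfrak t\to g\mathfrak b$, gives a map of graded algebras
$$\Psi:H_\bullet(P)\to\mathbb C[Y]\otimes\Lambda^\bullet\mathfrak t^*,\qquad\text{with}\quad \Psi\circ H(\rho)=\Phi .$$

Let $M^\circ\subset M$ be the open set where some linear combination of $x$ and $y$ is regular semisimple. Put $C^\circ=C\cap M^\circ$ and $Y^\circ=q^{-1}(C^\circ)$. The complement of $Y^\circ$ is the locus where some root vanishes on both $s$ and $t$, and so has codimension two. Moreover, $Y$ is smooth and contains a dense open affine space, by the Bruhat decomposition. Hence
$$\text{every invertible regular function on }Y^\circ\text{ is constant.}\tag{1}$$

**Lemma 1.**

(a) *$C^\circ$ is smooth, and $q:Y^\circ\to C^\circ$ is an étale $W$-torsor.*

(b) *Over $M^\circ$, the map $\Psi$ is an isomorphism onto $q_*\mathcal O_{Y^\circ}\otimes\Lambda^\bullet\mathfrak t^*$, and $\Phi$ is an isomorphism onto its $W$-invariants.*

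(c) *Étale locally on $M^\circ$, the space $\widetilde M$ is a disjoint union of pieces $M_w$, $w\in W$, each containing one sheet of $q$. For the resulting decomposition $P=\bigoplus P_w$, each component $\rho_w:K\to P_w$ is a quasi-isomorphism.*

*Proof.* The group $SL_2$ acts on pairs and preserves the commutator. We may therefore work over the open set where $x$ is regular semisimple. Pull back along the $W$-torsor
$$M'=G\times_T(\mathfrak t_{\rm reg}\times\mathfrak g)\longrightarrow\mathfrak g_{\rm rs}\times\mathfrak g .$$
The Grothendieck–Springer map is étale over $\mathfrak g_{\rm rs}$, and the Borel subalgebras containing $s\in\mathfrak t_{\rm reg}$ are the $w\mathfrak b$. So $\widetilde M$ pulls back to the disjoint union of the varieties
$$M_w=G\times_T(\mathfrak t_{\rm reg}\times w\mathfrak b),$$
each of which is closed in $M'$.

Choose a local section of $G\to G/T$. In the resulting coordinates the commutator is
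$$[s,y]=\sum_\alpha\alpha(s)\,y_\alpha e_\alpha ,$$
and each $\alpha(s)$ is a unit. Thus $K$ becomes the Koszul complex of the coordinates $y_\alpha$, for all roots $\alpha$, tensored with $\Lambda^\bullet\mathfrak t^*$ with zero differential. On $M_w$ the same description holds for $\widetilde K$, using only the roots of $w\mathfrak b$.

In both cases the zero scheme is $C'=G/T\times\mathfrak t_{\rm reg}\times\mathfrak t$. In both cases restriction is a quasi-isomorphism onto $\mathcal O_{C'}\otimes\Lambda^\bullet\mathfrak t^*$, compatibly with $\rho_w$. This proves (a), (c), and the assertion about $\Psi$. The assertion about $\Phi$ follows by Galois descent. ∎

**Lemma 2.** *$\Psi$ is an isomorphism from $H_\bullet(P)$ onto $R\otimes\Lambda^\bullet\mathfrak t^*$.*

*Proof.* The differential of $\widetilde K$ kills the trivial subbundle $\mathfrak t^*\otimes\mathcal O\subset\mathcal E^*$. So $\widetilde K$ is filtered by the subcomplexes $F^j=\Lambda^j\mathfrak t^*\wedge\widetilde K$, and
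$$F^j/F^{j+1}=\Lambda^j\mathfrak t^*\otimes\mathcal A[j].$$
By Ginzburg's theorem, $R\Gamma(F^j/F^{j+1})$ has homology only in homological degree $j$. Hence $R\Gamma(F^{j+1})$ has homology only in degrees $>j$, and $R\Gamma(\widetilde K/F^j)$ only in degrees $<j$. The long exact sequences give isomorphisms
$$H_j(P)\xleftarrow{\ \sim\ }H_jR\Gamma(F^j)\xrightarrow{\ \sim\ }\Lambda^j\mathfrak t^*\otimes H_0R\Gamma(\mathcal A).$$
Consequently $H_0(P)\cong R$ as a graded module, and multiplication $\Lambda^j\mathfrak t^*\otimes H_0(P)\to H_j(P)$ is an isomorphism.

Since $\Psi$ is $\Lambda^\bullet\mathfrak t^*$-linear, it remains to treat $H_0$. The module $H_0(P)\cong R$ is torsion-free over $\mathbb C[C_{\rm red}]$, so $\Psi$ is injective on it by Lemma 1(b). Its image is a subalgebra of $\mathbb C[Y]$ that is finite over $S$, and therefore lies in $R$. The image and $R$ have the same finite dimension in each degree, so they are equal. ∎

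## 3. The transfer and the proof of Theorem A

Let $\mathfrak m\subset S$ be the ideal of the origin.

**Proposition 3.** *There is a morphism $\tau:P\to K$ in the derived category of $S$-modules such that $\tau\rho$ becomes an isomorphism after localization at $\mathfrak m$.*

*Proof.* **Step 1: construction.** On a smooth variety $V$, write $\mathbb D=R\mathcal Hom(-,\omega_V[\dim V])$. If $L$ is the Koszul complex of any section of a vector bundle $\mathcal V$, the wedge product gives
$$\mathbb D L\cong L\otimes\det\mathcal V\otimes\omega_V\,[\dim V-\operatorname{rk}\mathcal V].$$
On $M$ this yields $\mathbb DK\cong K[\dim\mathfrak g]$.

On $\widetilde M$ the shift is the same, because
$$\dim\widetilde M-\operatorname{rk}\mathcal E=\dim G/B+\dim\mathfrak b=\dim\mathfrak g.$$
Let $\mathcal L$ be the pullback of $\omega_{G/B}$. Since $G\times_B\mathfrak n=T^*(G/B)$, we have $\det\mathcal E\cong\det\mathcal N\cong\mathcal L$. Since $\widetilde M$ is the total space of two copies of $G\times_B\mathfrak b$, we have $\omega_{\widetilde M}\cong\mathcal L\otimes(\det\mathcal E)^{-2}$. Thus $\det\mathcal E\otimes\omega_{\widetilde M}$ is trivial, and $\mathbb D\widetilde K\cong\widetilde K[\dim\mathfrak g]$.

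Grothendieck duality for the proper map $\pi$ now gives $\mathbb DP\cong P[\dim\mathfrak g]$. Define $\tau$ to be the composite
$$P\cong\mathbb DP[-\dim\mathfrak g]\xrightarrow{\ \mathbb D\rho\ }\mathbb DK[-\dim\mathfrak g]\cong K .$$

**Step 2: the generic value.** By Lemma 1, over $M^\circ$ the map $H_0(\tau)$ is an $\mathcal O_{C^\circ}$-linear map $q_*\mathcal O_{Y^\circ}\to\mathcal O_{C^\circ}$. As $q$ is finite étale there, this map has the form
$$h\mapsto\operatorname{Tr}_q(\gamma h)$$
for a unique regular function $\gamma$ on $Y^\circ$.

Grothendieck duality commutes with étale base change and is additive on disjoint unions. So in the setting of Lemma 1(c), the self-duality of $P$ preserves each summand $P_w$. The restriction of $\tau$ to $P_w$ is then dual to $\rho_w$, and is therefore an isomorphism. Hence $\gamma$ is a unit on every sheet.

By (1), $\gamma$ is a nonzero constant. It follows that $H_0(\tau\rho)$ is multiplication by $c=\gamma|W|\ne0$ on $C^\circ$.

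**Step 3: the value at the origin.** Since $K$ is a bounded complex of free modules, $\tau\rho$ is represented by a chain map $\theta:K\to K$. Let $\bar\theta_i\in\operatorname{End}(\Lambda^i\mathfrak g^*)$ be the value of $\theta_i$ at the origin. The polynomial $\theta_0$ equals $c$ on the dense subset $C^\circ$ of $C$, so $\bar\theta_0=c$.

The entries of $\partial$ are homogeneous quadrics. Comparing quadratic terms in $\partial\theta=\theta\partial$ gives $\partial\bar\theta_i=\bar\theta_{i-1}\partial$.

For $i\ge1$, the map $\partial$ is injective on the constant elements $\Lambda^i\mathfrak g^*\subset K_i$. Indeed, its value at $(x,y)$ is contraction with $[x,y]$, and commutators span $\mathfrak g$. Induction on $i$ gives $\bar\theta_i=c\cdot\mathrm{id}$ for all $i$. So every $\theta_i$ is invertible over $S_{\mathfrak m}$. ∎

*Proof of Theorem A.* Put $N_i=(R\otimes\Lambda^i\mathfrak t^*)^W$. By Lemma 2, $\Phi$ maps $H_i(K)$ into $N_i$. By Proposition 3, the map $H_i(K)_{\mathfrak m}\to(N_i)_{\mathfrak m}$ is split injective.

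Its cokernel is therefore a direct summand of a torsion-free $\mathbb C[C_{\rm red}]_{\mathfrak m}$-module. The cokernel vanishes at the generic point by Lemma 1(b), so it is zero. The kernel and cokernel of $H_i(K)\to N_i$ are thus finitely generated graded modules that vanish at $\mathfrak m$. Hence they vanish.

Finally, $N_i$ is a direct summand of a sum of copies of $R$, so it is maximal Cohen–Macaulay. Its rank is $\binom ri$ by Lemma 1. ∎

In particular, $\mathbb C[C]=R^W$ is normal and Cohen–Macaulay.

## 4. Detecting bad singularities

For a normal variety $Z$, the sections of $\omega_Z$ are the top-degree forms that are regular on the smooth locus. In characteristic zero, let $h:Z'\to Z$ be a log resolution with reduced exceptional divisor $D$. We use two standard facts.

* If $Z$ has rational singularities, then $h_*\omega_{Z'}=\omega_Z$ [KM, Theorem 5.10].
* If $Z$ is normal and Cohen–Macaulay, then $Z$ is Du Bois if and only if $h_*\omega_{Z'}(D)=\omega_Z$ [KSS, Theorem 1.1].

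For normal Cohen–Macaulay varieties, the non-rational locus and the non-Du Bois locus are closed, and their formation commutes with smooth pullback.

**Lemma 4.** *Let $Z$ be a normal affine variety over an algebraically closed field. Let $f:V\to Z$ be a dominant, generically étale morphism from a smooth variety, and let $E\subset V$ be a prime divisor. For $0\ne\eta\in\Gamma(Z,\omega_Z)$, put*
$$a(\eta)=1+\operatorname{ord}_E(f^*\eta).$$

1. *In characteristic zero, if $a(\eta)\le0$ for some $\eta$, then $Z$ does not have rational singularities.*
2. *In characteristic zero, if $Z$ is Cohen–Macaulay and $a(\eta)<0$ for some $\eta$, then $Z$ is not Du Bois.*
3. *In characteristic $p>0$, if $a(\eta)<0$ for some $\eta$, then $Z$ is not $F$-injective, and hence not Frobenius split.*

*Proof.* In characteristic zero, $f$ lifts to $Z'$ near the generic point of $E$, because $h$ is proper and birational. Regular forms pull back to regular forms, and logarithmic forms pull back to forms with at most a simple pole along $E$. The two facts above therefore give (1) and (2).

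For (3), local duality shows that $F$-injectivity implies surjectivity of the Cartier operator
$$\kappa:\Gamma(Z,\omega_Z)\to\Gamma(Z,\omega_Z).$$
On rational top forms, $\kappa$ commutes with separable extensions of function fields and satisfies $\kappa(u^p\eta)=u\,\kappa(\eta)$. It preserves regular forms on smooth varieties; see [BK, §1.3]. Applying this with a local equation of $E$ gives, for every integer $j$,
$$a(\eta)\ge pj+1\quad\Longrightarrow\quad a(\kappa\eta)\ge j+1,$$
where $a(0)=\infty$.

Since $\omega_Z$ is finitely generated, $a$ attains a minimum $m$, and $m\le-1$ by hypothesis. Then $m\ge pm+1$, so $a(\kappa\eta)\ge m+1$ for every $\eta$. Thus $\kappa$ is not surjective. ∎

## 5. Canonical forms with poles

In this section $\mathfrak g$ is either a complex semisimple Lie algebra, or $\mathfrak{gl}_n$ over any algebraically closed field. Lemma 1(a) holds in the second case with the same proof, and $C$ is irreducible by [MT].

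### 5.1. The forms

Let $\Omega=dg\,ds\,dt$ be the product of an invariant volume form on $G/T$ and a constant volume form on $\mathfrak t^2$. An element $w\in W$ acts on $dg$ by $\det(\mathrm{Ad}_{\dot w}|_{\mathfrak g/\mathfrak t})=\operatorname{sign}(w)$, and it fixes $ds\,dt$.

Call a polynomial $\Delta$ on $\mathfrak t^2$ *alternating* if $w\Delta=\operatorname{sign}(w)\Delta$ for all $w$. In positive characteristic we consider only reductions of alternating polynomials over $\mathbb Z$. For alternating $\Delta$, the form $\Delta\Omega$ descends to a form $\eta_\Delta$ on $C^\circ$.

**Lemma 5.** *The form $\eta_\Delta$ extends to a section of the canonical sheaf of the normalization of $C_{\rm red}$.*

In characteristic zero this also follows from Ginzburg's description of the canonical sheaf [Gi]. We give a direct proof that covers both cases.

*Proof.* Let $C^1\subset C$ be the open set where $x$ is regular, meaning that its centralizer has dimension $r$. Let $F_1,\dots,F_r:\mathfrak g\to\mathfrak g$ be the gradients of the basic invariant polynomials. For $\mathfrak{gl}_n$, take $F_i(x)=x^{i-1}$ instead.

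At a regular $x$, the $F_i(x)$ form a basis of the centralizer. This is Kostant's theorem [Ko], and for $\mathfrak{gl}_n$ it is linear algebra. Writing $y=\sum c_iF_i(x)$ therefore identifies $C^1$ with $\mathfrak g_{\rm reg}\times\mathbb A^r$.

Let $\delta$ be the product of the positive roots. Up to nonzero constants,
$$dx=\delta(s)^2\,dg\,ds,\qquad \det\bigl(F_1(s),\dots,F_r(s)\bigr)=\delta(s).$$
Hence, up to a nonzero constant,
$$\eta_\Delta=\frac{\Delta\bigl(s,\sum c_iF_i(s)\bigr)}{\delta(s)}\;dx\,dc .$$
The numerator is alternating in $s$. So the fraction is a polynomial in $s$ and $c$ that is $W$-invariant in $s$; for $\mathfrak{gl}_n$ this holds over $\mathbb Z$. It is therefore a polynomial in $x$ and $c$. Thus $\eta_\Delta$ is regular on the smooth open set $C^\circ\cup C^1$.

It remains to show that the complement of $C^\circ\cup C^1$ has codimension at least two. Divide $\mathfrak g$ into finitely many classes using the Jordan decomposition $x=x_s+x_n$. A class is given by the Levi subalgebra $\mathfrak l=\mathfrak g_{x_s}$ and the nilpotent orbit of $x_n$ in $\mathfrak l$, up to conjugacy. Each class is irreducible of dimension $\dim\mathfrak g-\dim\mathfrak g_x+\dim\mathfrak z(\mathfrak l)$.

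The preimage of a class in $C$ is therefore irreducible of dimension $\dim\mathfrak g+\dim\mathfrak z(\mathfrak l)$. Its codimension is the semisimple rank of $\mathfrak l$. Suppose that this codimension is at most one and that $x$ is not regular. Then $\mathfrak l$ has semisimple rank one and $x$ is semisimple. In that case $x$ commutes with a regular semisimple element, so the preimage meets $C^\circ$, necessarily in a dense open subset. ∎

### 5.2. The divisor

**Proposition 6.** *Let $\mathfrak g$ be complex semisimple of rank $r$, with a Lie algebra grading*
$$\mathfrak g=\mathfrak g_{-2}\oplus\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1\oplus\mathfrak g_2,\qquad\mathfrak t\subset\mathfrak g_0 .$$
*Let $\Delta\ne0$ be a homogeneous polynomial of degree $d$ on $\mathfrak t^2$. Then there are a smooth variety $V$ birational to $Y$ and a prime divisor $E\subset V$ such that $q$ induces a morphism $V\to C$ and*
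$$1+\operatorname{ord}_E(\Delta\Omega)\ \le\ d+2r-\dim\mathfrak g_1 .\tag{2}$$

*Proof.* Put $b_j=\dim\mathfrak g_j$. Choose the positive roots so that $\mathfrak g_1\oplus\mathfrak g_2\subset\mathfrak n$. Let $N^-$ be the opposite maximal unipotent subgroup, let $N_0=\exp(\mathfrak n\cap\mathfrak g_0)$, and put $Q=N^-\times N_0$. The map
$$Q\times\mathfrak g_1\times\mathfrak g_2\to G/T,\qquad(n^-,n_0,v,z)\mapsto n^-n_0\exp(v+z)T,$$
is an open immersion of an affine space. In these coordinates the nowhere vanishing form $\Omega$ is a constant volume form.

Choose an affine hyperplane $H\subset\mathfrak t^2$ that does not contain $0$, and put $V_0=H\times\mathfrak g_1\times\mathfrak g_2$. The substitution
$$(s,t)=\epsilon\,(s',t'),\qquad v=\epsilon^{-1}v',\qquad z=\epsilon^{-2}z',\qquad (s',t')\in H,$$
identifies $Q\times\mathbb G_m\times V_0$ with an open subset of $Y$. Up to a nonzero constant,
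$$\Delta\Omega=\epsilon^{\,d+2r-1-b_1-2b_2}\;\Delta(s',t')\;d\epsilon\wedge\mathrm{vol}_{Q\times V_0}.\tag{3}$$

Put $\varphi(s')=[z',s']+\frac12[v',[v',s']]\in\mathfrak g_2$. Because the grading stops in degree two,
$$\mathrm{Ad}_{\exp(v+z)}\,s=\epsilon s'+[v',s']+\epsilon^{-1}\varphi(s'),\tag{4}$$
and likewise for $t$.

The locus $\{\varphi(s')=\varphi(t')=0\}\subset V_0$ is defined by $2b_2$ equations and contains $H\times0\times0$. Let $\Gamma$ be an irreducible component of this locus containing $H\times0\times0$, with its reduced structure. By Krull's theorem, its codimension $k$ satisfies $k\le2b_2$. Since $\Delta$ is homogeneous and nonzero, it does not vanish identically on $H$, and hence not on $\Gamma$. Shrink $V_0$ around a general point of $\Gamma$, so that $\Gamma$ is smooth and $\Delta(s',t')$ is a unit.

Blow up $\{0\}\times\Gamma$ in $\mathbb A^1\times V_0$. Take the chart on which $\epsilon$ generates the ideal of the exceptional divisor, and let $V$ be the product of this chart with $Q$. Put $E=\{\epsilon=0\}$. If $k=0$, the blow-up is an isomorphism.

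The functions $\varphi(s')/\epsilon$ and $\varphi(t')/\epsilon$ are regular on $V$. By (4), $q$ extends to a morphism $V\to C$. The centre of the blow-up has codimension $k+1$, so the Jacobian vanishes to order $k$ along $E$. By (3),
$$1+\operatorname{ord}_E(\Delta\Omega)=d+2r-b_1-2b_2+k\le d+2r-b_1 .\qquad∎$$

Since $V$ is normal and has the same function field as $Y$, the morphism $V\to C$ lifts to a birational morphism $V\to X$. Both morphisms are generically étale, so Lemma 4 applies to them.

## 6. Proofs of Theorems B and C

### 6.1. Classical types

List the monomials in two variables in order of nondecreasing degree. In type $A$ keep all of them. In types $B$ and $C$ keep those of odd degree, and in type $D$ keep those of even degree.

Put $\ell=n$ for $\mathfrak{sl}_n$, and $\ell=r$ in the other cases. Let $m_1,\dots,m_\ell$ be the first $\ell$ monomials kept. In the standard coordinates on $\mathfrak t$, set
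$$\Delta=\det\bigl(m_j(s_i,t_i)\bigr)_{1\le i,j\le\ell},\qquad d=\sum_j\deg m_j .$$
This polynomial is nonzero, because its $\ell!$ terms are distinct monomials. It is alternating under permutations, and the parity conditions give the required behaviour under sign changes.

In type $A$, translations of the plane act unipotently on the span of the $m_j$. So $\Delta$ is invariant under adding scalar matrices to $s$ and $t$. In particular, it remains nonzero on traceless pairs.

We use the following gradings.

* For $\mathfrak{sl}_n$, use two blocks of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$.
* For $\mathfrak{sp}_{2r}$, use a Lagrangian splitting, so that $\mathfrak g_1=S^2\mathbb C^r$.
* For $\mathfrak{so}_m$, use two dual isotropic subspaces of dimension $j=\lceil r/2\rceil$. Then $\mathfrak g_1=\mathbb C^j\otimes\mathbb C^{m-2j}$ and $\mathfrak g_2=\Lambda^2\mathbb C^j$.

The right side of (2) takes the following values.

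| $\mathfrak g$ | $\dim\mathfrak g_1$ | first case | $d$ | $d+2r-\dim\mathfrak g_1$ |
|---|---|---|---|---|
| $\mathfrak{sl}_n$ | $\lfloor n^2/4\rfloor$ | $n=21$ | $\sum_{e=0}^5e(e+1)=70$ | $70+40-110=0$ |
| $\mathfrak{so}_{2r+1},\ \mathfrak{sp}_{2r}$ | $r(r+1)/2$ | $r=10$ | $2\cdot1+4\cdot3+4\cdot5=34$ | $34+20-55=-1$ |
| $\mathfrak{so}_{2r}$ | $\lfloor r^2/2\rfloor$ | $r=11$ | $3\cdot2+5\cdot4+2\cdot6=38$ | $38+22-60=0$ |

We check that the last column decreases strictly from these cases on. When $\ell$ increases to $\ell+1$, the quantity $d+2r$ increases by $e+2$, where $e=\deg m_{\ell+1}$. At most $\ell$ of the monomials kept have degree less than $e$.

* In type $A$ this says $e(e+1)/2\le\ell$, and $e\ge6$ when $\ell\ge21$. So $\dim\mathfrak g_1$ increases by at least $\ell/2\ge e(e+1)/4>e+2$.
* In the other types it gives $e\le\sqrt{4\ell+1}$. For $\ell\ge10$, the dimension of $\mathfrak g_1$ increases by at least $\ell>\sqrt{4\ell+1}+2\ge e+2$.

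### 6.2. Type $E_8$

In the standard coordinates for the roots, grade by twice the last coordinate. Then $\dim\mathfrak g_1=64$ and $\dim\mathfrak g_2=14$.

The group $W(E_8)$ has a unique irreducible representation $\phi$ of dimension $4480$, and it occurs in $S^{16}\mathfrak t^*$. This is $\phi_{4480,16}$ in [Ca, §13.2]. By uniqueness, $\phi\cong\phi^*\otimes\operatorname{sign}$. Hence the sign character occurs in $\phi\otimes\phi$, and therefore in $S^{16}\mathfrak t^*\otimes S^{16}\mathfrak t^*$.

So there is a nonzero alternating $\Delta$ of degree $32$. The right side of (2) is $32+16-64=-16$.

### 6.3. Proof of Theorem B

For the simple Lie algebras listed in (1), the assertions about $C$ follow from Lemmas 4 and 5, Proposition 6, and the computations above. Here we use that $C$ is normal and Cohen–Macaulay.

For a direct sum of Lie algebras, $C$ is the product of the commuting schemes of the summands. Taking smooth points in the other factors proves the general case. The bad loci are closed and stable under dilation, so they contain the origin.

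For the group statement, let $x,y$ be infinitesimal elements of $\mathfrak g$ over a local Artin $\mathbb C$-algebra. Then $e^xe^ye^{-x}=\exp(e^{\operatorname{ad}x}y)$, and $e^{\operatorname{ad}x}-1$ is $\operatorname{ad}x$ times an invertible operator. So $e^x$ and $e^y$ commute if and only if $[x,y]=0$.

The exponential map thus identifies the completion of $C$ at $0$ with the completion of $\mathrm{Hom}(\mathbb Z^2,G)$ at the trivial representation. By Artin approximation, these two pointed schemes have a common étale neighbourhood. This proves (1).

For (2), note that $Y^\circ$ is an open subset of $X$, by Lemma 1(a). By Ginzburg's theorem, $\omega_X$ has a nowhere vanishing section. By (1) of Section 2, its restriction to $Y^\circ$ is a constant multiple of $\Omega$. So $\Omega\in\Gamma(X,\omega_X)$.

Proposition 6 with $\Delta=1$, together with Lemma 4, now shows that $X$ does not have rational singularities whenever $\dim\mathfrak g_1\ge2r$. The gradings of §6.1 satisfy this inequality for $\mathfrak{sl}_n$ with $n\ge7$, for $B_r$ and $C_r$ with $r\ge3$, and for $D_r$ with $r\ge4$. For $G_2,F_4,E_6,E_7,E_8$, grade by the coroot of the highest root. Then $\dim\mathfrak g_1=4,14,20,32,56$ respectively, which is at least $2r$ in each case. ∎

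### 6.4. Proof of Theorem C

Work with $\mathfrak{gl}_n$ in characteristic $p$, using the determinant $\Delta$ and the two-block grading of §6.1. The proof of Proposition 6 applies with two changes.

First, $\mathfrak g_2=0$. We replace $\exp(v)$ by $1+v$, and then $\mathrm{Ad}_{1+v}s=s+[v,s]$. No blow-up is needed.

Second, write $\mathfrak t$ as the direct sum of the scalar matrices and $\mathfrak t'=\{s:s_n=0\}$. We rescale only the $\mathfrak t'$-components of $s$ and $t$, and include the two scalar components in $Q$. This is possible because $\Delta$ does not depend on the scalar components.

We obtain
$$1+\operatorname{ord}_E(\Delta\Omega)=d+2(n-1)-\lfloor n^2/4\rfloor,$$
which is negative for $n\ge22$. The morphism $V\to C$ is generically étale and lifts to the normalization of $C_{\rm red}$. By Lemmas 5 and 4(3), this normalization is not $F$-injective.

It remains to recall that a Frobenius splitting $\sigma$ of an affine domain $A$ extends to its normalization $\bar A$. Extend $\sigma$ to the fraction field, and let $\mathfrak c\neq 0$ be the conductor. For $b\in\bar A$ and $c\in\mathfrak c$, we have $b\,\sigma(c)=\sigma(b^pc)\in A$, so $\sigma(\mathfrak c)\subset\mathfrak c$. Then $\sigma(b)c=\sigma(bc^p)\in\mathfrak c$. Thus $\sigma(b)\mathfrak c\subset\mathfrak c$, and $\sigma(b)$ is integral over $A$.

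Hence $C_{\rm red}$ is not Frobenius split. ∎

## 7. Proof of Theorem D

We must find a bad point of $C(\mathfrak{gl}_n)$ whose $\mathbb C[x,y]$-module has only two generators. Take
$$n=72,\qquad L=\bigl(\mathbb C[x,y]/(x,y)^8\bigr)^{\oplus2}.$$
The argument is a form of the Flenner–Watanabe obstruction to rationality for graded rings.

**A chart.** For $(x,y,v_1,v_2)\in C(\mathfrak{gl}_n)\times(\mathbb C^n)^2$, let $A$ be the $72\times72$ matrix with columns
$$x^ay^bv_j\qquad(a+b\le7,\ j=1,2).$$
We assign degree $a+b$ to the corresponding index. Let $\widetilde U=\{\det A\ne0\}$ and $U=\{A=I\}$. An element $g\in GL_n$ changes $A$ to $gA$, so
$$\widetilde U\cong GL_n\times U.$$
The affine scheme $U$ contains a point $u_0$ representing $L$. By Theorem A, $U$ is a normal Cohen–Macaulay variety, of dimension $3n$.

**A contracting action.** The dilation $(x,y)\mapsto(\epsilon x,\epsilon y)$ changes $A$ to $A\lambda(\epsilon)$, where $\lambda(\epsilon)=\operatorname{diag}(\epsilon^{a+b})$. On $GL_n\times U$ it therefore acts by right translation on the first factor, and on the second factor by
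$$\epsilon*(x,y,v_1,v_2)=\lambda(\epsilon)^{-1}\cdot(\epsilon x,\epsilon y,v_1,v_2).$$

On $U$, the vectors $v_j$ are constant, and so are the columns of $x$ and $y$ of degree at most $6$. An entry in a column of degree $7$ and a row of degree $i$ has weight $8-i>0$. So the action extends to a morphism $\mathbb A^1\times U\to U$ that contracts $U$ to $u_0$.

**A form of negative weight.** Take the type $A$ determinant $\Delta$ of §6.1 with $n=72$. There are $66$ monomials of degree at most $10$, so
$$\deg\Delta=\sum_{e=0}^{10}e(e+1)+6\cdot11=506 .$$
The degree of $\det A$ in $(x,y)$ is $2\sum_{e=0}^7e(e+1)=336$. Let $dv_j$ be the standard volume form on the $j$-th copy of $\mathbb C^n$. By Lemma 5,
$$\widetilde\eta=(\det A)^{-2}\,\eta_\Delta\wedge dv_1\wedge dv_2$$
is a nonzero section of $\omega_{\widetilde U}$. It is $GL_n$-invariant, and its weight under dilation is
$$506+2\cdot72-2\cdot336=-22 .$$
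So $\widetilde\eta$ is the product of a bi-invariant volume form on $GL_n$ and a nonzero section $\eta_U$ of $\omega_U$ of weight $-22$.

Choose a smooth irreducible locally closed hypersurface $H$ in the smooth locus of $U$, transverse to the $\mathbb G_m$-orbits. The morphism
$$f:\mathbb A^1\times H\to U,\qquad(\epsilon,u)\mapsto\epsilon*u,$$
is generically étale. By homogeneity, $f^*\eta_U=\epsilon^{-23}\,d\epsilon\wedge\beta$ for a nonzero top form $\beta$ on $H$. By Lemma 4(2), $U$ is not Du Bois.

The non-Du Bois locus of $U$ is closed and $\mathbb G_m$-stable, so it contains $u_0$. Consequently $C(\mathfrak{gl}_{72})$ is not Du Bois at any pair representing $L$.

**Passage to Quot schemes.** Let $m=\operatorname{rk}\mathcal F\ge2$. Consider the tuples $(x,y,v_1,\dots,v_m)$ for which the $v_j$ generate $\mathbb C^{72}$ under $x$ and $y$. They form an open subscheme of $C(\mathfrak{gl}_{72})\times(\mathbb C^{72})^m$, which is a $GL_{72}$-torsor over $\mathrm{Quot}^{72}(\mathcal O_{\mathbb A^2}^m)$; see [St, §3.2]. Since $L$ is a quotient of $\mathcal O_{\mathbb A^2}^m$, this Quot scheme is not Du Bois at the corresponding point.

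Finally, consider a general surface and any $n\ge72$. Choose étale coordinates and a trivialization of $\mathcal F$ near a point. Take the quotient $L$ at that point, together with length one quotients at $n-72$ other distinct points. Near this quotient, $\mathrm{Quot}^n(\mathcal F)$ is étale locally the product of $\mathrm{Quot}^{72}(\mathcal O_{\mathbb A^2}^m)$ near $L$ and a smooth variety. Hence it is not Du Bois. ∎
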